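# Inverse scattering at fixed energy for massive charged Dirac fields in stationary black holes without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study massive charged Dirac fields outside a smooth stationary black hole. No spatial symmetry, analyticity or field equation is assumed. We prove that the reflection operator at one real energy, measured on an arbitrarily small piece of one horizon, determines the spatial manifold, its metric and the coefficients of the stationary Dirac equation. For neutral fields, one nonzero energy determines the Lorentzian metric. For charged fields, two energies determine the metric and the electromagnetic field. The result is unconditional for compact exteriors bounded by non-degenerate Killing horizons. With ergoregions or other ends, it recovers the region where the Killing field is timelike, provided the direct problem is well posed.

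## 1. Introduction and statement of the main result

A black hole can be studied through the waves that it scatters. Daudé and Nicoleau [DN1] showed that the reflection coefficients of massless Dirac fields at a single energy determine a de Sitter-Reissner-Nordström (dS-RN) black hole. Gobin [G1] extended this to massive charged fields, and Kerr-Newman-de Sitter black holes are treated in [DN2]. These works lead to a more basic question: does one energy determine a black hole that is not known in advance to be symmetric?

The papers just quoted separate variables and complexify the angular momentum. So do the results on Liouville surfaces [DKN] and Stäckel manifolds [G2]. For the scalar Laplacian on a general asymptotically hyperbolic manifold, one energy gives the Taylor series of the metric at infinity [JS], and all energies give the manifold [SB].

The fixed energy problem is a singular version of the anisotropic Calderón problem. That problem was recently solved for smooth metrics in [O1], with extensions in [O2, CFKU]. These theorems concern second order operators that are smooth up to the boundary. For Dirac operators, the global results that we know of assume a Euclidean metric [ST] or analyticity [V]. In this paper we answer the question for general smooth stationary black holes.

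### 1.1 Stationary black holes

A *stationary exterior* is a spacetime $\mathbb R_t\times\Sigma^\circ$ with metric and electromagnetic potential
$$g=N^2(dt+\theta)^2-h,\qquad A=-V(dt+\theta)+\mathbf a. \tag{1.1}$$
Here $\Sigma$ is a connected oriented 3-manifold with nonempty boundary. The Riemannian metric $h$, the functions $N,V$ and the 1-forms $\theta,\mathbf a$ are smooth up to the boundary, and $N>0$ in $\Sigma^\circ$. On each boundary component, $N=0$, $V$ is constant, and $|dN|$ is a constant $\kappa>0$.

The boundary components thus represent non-degenerate Killing horizons. Their number and the topology of $\Sigma$ are arbitrary. The dS-RN exterior is the case $\Sigma=[r_-,r_+]\times\mathbb S^2$, $h=F^{-1}dr^2+r^2d\omega^2$, $N=\sqrt F$, $V=Q/r$, $\theta=\mathbf a=0$.

### 1.2 The reflection operator and statement of the result

Fix a mass $m>0$, a charge $q\in\mathbb R$ and an energy $\lambda\in\mathbb R$. With $\sigma^j$ the Pauli matrices, put $\alpha^j=\sigma^j\otimes\sigma^3$, $\beta=1\otimes\sigma^1$ and $\gamma_5=1\otimes\sigma^3$. The field $e^{-i\lambda t}N^{-1/2}u$ solves the Dirac equation if and only if $Pu=0$, where
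$$P=-i\alpha^j(\nabla_j-i\mathcal A_j)+m\beta+\Theta_j\,\sigma^j\otimes 1-w, \tag{1.2}$$
$$w=\frac{\lambda-qV}{N},\qquad \mathcal A=q\mathbf a-\lambda\theta,\qquad \Theta=\pm\tfrac14N*d\theta .$$
Here $\nabla$ is the spin connection of $h$, and the sign is a matter of convention. To obtain (1.2), use the frame $N^{-1}\partial_t$, $e_j-\theta(e_j)\partial_t$. The factor $N^{-1/2}$ removes $dN$ from the divergences of these fields, and $\Theta$ comes from the totally antisymmetric part of the connection.

Let $\varrho$ be the distance to $\partial\Sigma$ and $\alpha^3=\alpha(d\varrho)$. Near each horizon, $w-\nu/\varrho$ is smooth, where $\nu=(\lambda-qV|_{\partial\Sigma})/\kappa$. Solutions oscillate like $\varrho^{i\nu\alpha^3}$ there.

Let $\Gamma\subset\mathbb R^2$ be a disc whose closure is conformally embedded in $\partial\Sigma$, so that $h|_\Gamma=\Omega^2|dx'|^2$. We orient $\Sigma$ by the coordinate directions and the inward normal, and use this frame to trivialize spinors over $\Gamma$. The scattering data of $u$ are the half-density
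$$\operatorname{tr}u=\Omega\lim_{\varrho\to0}\varrho^{-i\nu\alpha^3}u .$$
Its components $\operatorname{tr}_\pm u$, on which $\alpha^3=\pm1$, are the incoming and outgoing waves.

If $\Sigma$ is compact, every $f\in C_c^\infty(\Gamma;\mathbb C^2)$ gives a unique solution $u^f$ with $\operatorname{tr}_+u^f=f$ on $\Gamma$ and no incoming wave elsewhere (Proposition 2.3). The *reflection operator* is
$$R(\lambda)f=\operatorname{tr}_-u^f|_\Gamma .$$

**Theorem 1.1.** *Consider two stationary exteriors with $\Sigma_1,\Sigma_2$ compact. Assume that at one energy $\lambda\in\mathbb R$,*
$$R_2(\lambda)=e^{ic}R_1(\lambda)\quad\text{on }\Gamma \tag{1.3}$$
*for some real constant $c$. Then there is an isometry $\Psi:(\Sigma_1^\circ,h_1)\to(\Sigma_2^\circ,h_2)$, which extends by the identity to $\Gamma$, such that*
$$\Psi^*w_2=w_1,\qquad \Psi^*(N_2\,d\theta_2)=N_1\,d\theta_1,\qquad \Psi^*d\mathcal A_2=d\mathcal A_1 .$$

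**Corollary 1.2.** *Assume moreover that $H^1(\Sigma_1;\mathbb R)=0$.*

1. *If $q=0$ and $\lambda\ne0$, the two spacetimes are isometric.*
2. *If $q\neq0$ and (1.3) holds at two energies, there is an isometry of the spacetimes that preserves the electromagnetic field.*

For a rotating black hole, take $\partial_t$ to be the generator of the horizon containing $\Gamma$, and let $\Sigma$ describe the adjacent region where it is timelike. Then $\Sigma$ is not compact. The rest of the spacetime enters through an outgoing Green operator, defined in Section 2.1, which also defines $R(\lambda)$.

**Theorem 1.3.** *Theorem 1.1 and Corollary 1.2 remain true for noncompact $\Sigma_j$ under two assumptions. Each $P_j$ has an outgoing Green operator, and every Cauchy sequence of $\Sigma_j$ along which $w_j$ is bounded converges in $\Sigma_j$.*

**Remark 1.4.**

1. The conclusion of Theorem 1.1 lists all the coefficients of $P$, up to gauge and a flat connection. No further local quantity can be recovered at one energy.
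2. For dS-RN, $R(\lambda)$ is, up to a constant phase, the restriction to $\Gamma$ of the sum of the partial reflection matrices of [G1]. The constant $c$ accounts for the origin of the Regge-Wheeler variable.
3. The second assumption of Theorem 1.3 holds at an ergosurface on which $\lambda-qV$ stays away from zero. We do not prove existence of the Green operator for noncompact $\Sigma$, and we claim nothing inside an ergoregion.

### 1.3 Overview of the proof

We study the *transfer functional* $T_y:u_1^f\mapsto u_2^f(y)$, and show that it is evaluation at a point.

Section 2 solves the direct problem. In Section 3 we prove that, near the horizon, $T_y$ is close to a point evaluation on the scale of the hyperbolic metric $\varrho^{-2}h$. In Section 4 we prove that if $T_y$ is bounded on balls of radius $s$, then it differs from a point evaluation by a high power of $s$. Section 5 uses this gain to shrink the radius to zero. Section 6 makes the result global.

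The scheme of Section 5 is taken from [O1]. This includes the transfer on shrinking spheres, the negatively curved auxiliary metric, the comparison of degree raising and lowering operators, and the bootstrap in the radius. The touching ball of Section 6 also comes from there. Normalizing coordinates by real parts and using a conformal Killing equation are ideas of [O2], also used in [CFKU].

The theorems of those papers do not apply here, and we prove all the steps we need. They start from a region where the two operators are already known to agree, which they obtain from the boundary Taylor series. We start at the singular boundary itself and use only its leading symbol. This start, the moment analysis for Dirac systems and the identification of the coefficients are the new parts of the argument.

We use standard interior elliptic theory, including the three-ball inequality for systems with scalar Laplace principal part. We also use Hörmander's Carleman estimate, recalled in Section 3.2.

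## 2. Direct scattering problem

### 2.1 The boundary value problem

We work with any operator (1.2) having real coefficients, with $\mathcal A,\Theta$ smooth and $w-\nu/\varrho$ smooth near each boundary component. The constant $\nu$ may be zero, so ordinary boundaries are allowed.

Let $\mathbf H$ be the space of spinors that are $H^1$ in the interior and for which $v=\varrho^{-i\nu\alpha^3}u$ is $H^1$ near the boundary. Then $P:\mathbf H\to L^2$ is bounded, and
$$\langle Pu,u'\rangle-\langle u,Pu'\rangle=i\langle \operatorname{tr}_+u,\operatorname{tr}_+u'\rangle-i\langle \operatorname{tr}_-u,\operatorname{tr}_-u'\rangle . \tag{2.1}$$

An *outgoing Green operator* is a continuous map $G:L^2_c\to\mathbf H_{loc}$ with the following properties.

- **(G1)** $PG=1$ and $\operatorname{tr}_+G=0$. Moreover $GPu=u$ for compactly supported $u\in\mathbf H$ with $\operatorname{tr}_+u=0$.
- **(G2)** The adjoint $G^\dagger$ has the same properties with $\operatorname{tr}_-$ in place of $\operatorname{tr}_+$.
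- **(G3)** $\operatorname{Im}\langle GF,F\rangle\ge0$.

These are the usual properties of a limiting absorption resolvent.

Set $u^f=e-GPe$, where $e\in\mathbf H$ is compactly supported and $\operatorname{tr}_+e=f$. Define $u^{\dagger f}$ and $R^\dagger$ in the same way from $G^\dagger$. By (2.1),
$$\langle u^f,F\rangle=-i\langle f,\operatorname{tr}_+G^\dagger F\rangle,\qquad \langle F,u^{\dagger f}\rangle=-i\langle \operatorname{tr}_-GF,f\rangle,\qquad R^\dagger=R^* . \tag{2.2}$$
For compactly supported $v\in \mathbf H$ we have
$$GPv=v-u^{\operatorname{tr}_+v}. \tag{2.3}$$

**Normal form.** Extend $\Omega$ to a positive function on $\Sigma$. Replace $h,u,P$ by $\Omega^{-2}h$, $\Omega u$, $\Omega^2P\Omega^{-1}$. We keep this normalization until Section 5.4. In normal coordinates $(x',x_3)$ for the new metric, and a frame parallel along the normals,
$$i\alpha^3P=\partial_3-D,\qquad D=a^1(x)\partial_1+a^2(x)\partial_2+\frac{i\nu\alpha^3}{x_3}+\text{(smooth matrix)} .$$
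The symbol $a(x,\xi)=a^j\xi_j$ anticommutes with $\alpha^3$ and satisfies $a^2=-|\xi|_x^2$. At $x_3=0$ it equals $a_0(\xi)=-\alpha^3(\alpha^1\xi_1+\alpha^2\xi_2)$.

Traces are now defined using $x_3$, which replaces $R$ by $\Omega^{-i\nu}R\,\Omega^{-i\nu}$. The *model operator* $P_0$ on $\mathbb R^3_+$ has $D=a_0(\partial')+i\nu\alpha^3/x_3$.

**Lemma 2.1.** *The following statements hold, also with the signs $\pm$ exchanged.*

*(a) Let $v=x_3^{-i\nu\alpha^3}u\in\dot H^1(\mathbb R^3_+)$. If $\operatorname{tr}_+u=0$, then $\|\nabla v\|\lesssim\|P_0u\|$. If $P_0u=0$, the Fourier transforms of $\operatorname{tr}_+u$ and $\operatorname{tr}_-u$ have the same modulus.*

*(b) Locally up to the boundary, $\|u\|_{\mathbf H}\lesssim\|Pu\|+\|\operatorname{tr}_+u\|_{H^{1/2}}+\|u\|$. The corresponding estimates hold for tangential derivatives.*

*(c) Let $z,F\in L^2_{loc}$ satisfy $\langle Pv,z\rangle=\langle v,F\rangle$ for all compactly supported $v\in\mathbf H$ with $\operatorname{tr}_+v=0$. Then $z\in\mathbf H_{loc}$, $Pz=F$ and $\operatorname{tr}_-z=0$.*

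*Proof.* Fourier transformation and scaling reduce (a) to the equation $u'=(ia_0(\xi)+i\nu\alpha^3/x_3)u+F$ with $|\xi|=1$. The matrix $ia_0(\xi)$ is Hermitian with eigenvalues $\pm1$, so the estimate holds for $u$ supported in $x_3\ge C$. The equation for $v$ has bounded coefficients, whence
$$\|v\|_{H^1(\mathbb R_+)}\lesssim\|F\|+\|v\|_{L^2(0,C+1)} .$$
If $F=0$, then $\langle\alpha^3u,u\rangle$ is constant, and therefore zero. This proves the second assertion and shows that the kernel is trivial when $\operatorname{tr}_+u=0$. Compactness then removes the last term.

Part (b) follows by freezing coefficients. Tangential regularity and (c) follow by applying (b) to tangential Friedrichs mollifications. This is legitimate because the coefficients of the equation for $v$ are bounded together with all their tangential derivatives. ∎

### 2.2 Unique continuation from the horizon

To work *at scale $\varepsilon$* near $p\in\Gamma$ means to substitute $x\mapsto p+\varepsilon x$ and multiply $P$ by $\varepsilon$. The singular term is unchanged, and the other coefficients converge smoothly to those of $P_0$. Constants below are uniform for small $\varepsilon$ and for $p$ in compact subsets of $\Gamma$.

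Let $B_\rho^+$ be the half-ball of radius $\rho$ and $D_\rho$ its flat face. Let $\mathcal N(B_\rho^+)$ be the space of solutions there with $\operatorname{tr}_+u=0$.

**Lemma 2.2.** *For every $\vartheta<1$ there are $\rho,C>0$ such that, for $u\in\mathcal N(B_1^+)$,*
$$\|u\|_{L^2(B^+_\rho)}\le C\|\operatorname{tr}u\|_{H^{-1}(D_1)}^{\vartheta}\|u\|_{L^2(B_1^+)}^{1-\vartheta}.$$
*The same holds under the condition $\operatorname{tr}_-u=0$. In particular, a solution on a connected domain vanishes if its trace vanishes on a disc.*

*Proof.* Put $t=x_3+\mu|x'|^2$, $\phi(t)=e^{-C_1t}-1$ and $\Phi=-n\log x_3+\tau\phi(t)$. We first show that, for $C_1,n$ large and then $\mu$ small,
$$\|x_3^{-1}e^\Phi z\|\lesssim\|e^\Phi Pz\|,\qquad \tau\geq0,\quad z\in C_c^\infty(\{x_3>0,\ t<\mu/4\}). \tag{2.4}$$
Use coordinates along the gradient lines of $t$. Up to an invertible factor, $P=\partial_t+A(t)+O(1/x_3)$, with $A(t)$ symmetric and elliptic of order one on the slices. The derivatives of $x_3$ along the slices are $O(\mu)$. So if $n\mu\le1$, the conjugated operator is $\partial_t+S+O(1/x_3)$, where $S=A-\Phi_t$. For $\zeta=e^\Phi z$,
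$$\|(\partial_t+S)\zeta\|^2=\|\partial_t\zeta\|^2+\|S\zeta\|^2+\langle(\Phi_{tt}-A_t)\zeta,\zeta\rangle .$$
On each slice, ellipticity gives $|\langle A_t\zeta,\zeta\rangle|\le C(\|S\zeta\|+\|\Phi_t\zeta\|+\|\zeta\|)\|\zeta\|$. Also $\Phi_{tt}\ge n/(2x_3^2)+C_1\tau|\phi'|$. Hence the right side is at least $\frac n4\|\zeta/x_3\|^2$, which absorbs the $O(1/x_3)$ term. This proves (2.4).

Now normalize $\|u\|_{L^2(B_1^+)}=1$, and let $d$ be the norm of the trace. On $B^+_{3/4}$ all tangential derivatives of $v$ are bounded. By interpolation, each derivative of the trace is $O(d^{\vartheta'})$ for every $\vartheta'<1$.

Integrate the equation for $v$ in $x_3$, and form the $n$-th Picard iterate starting from $\operatorname{tr}u$. This gives a spinor $u_n$ with
$$u_n=O(d^{\vartheta'}),\qquad u-u_n=O(x_3^{n+1}),\qquad Pu_n=O(d^{\vartheta'}x_3^n).$$
The order of vanishing allows us to apply (2.4) to a cutoff of $u-u_n$. With $t_0=\mu/8$ and $t_1<t_0$, we get
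$$e^{\tau\phi(t_1)}\|u-u_n\|_{L^2(t<t_1)}\lesssim d^{\vartheta'}+e^{\tau\phi(t_0)}.$$
Optimizing in $\tau$ gives the exponent $\vartheta'(1-\phi(t_1)/\phi(t_0))$. It is as close to $1$ as we wish. ∎

**Proposition 2.3.** *If $\Sigma$ is compact, $P$ has a unique outgoing Green operator at every real energy.*

*Proof.* If $Pu=0$ and $\operatorname{tr}_+u=0$, then (2.1) gives $\operatorname{tr}_-u=0$, so $u=0$. The same holds with the signs exchanged. By Lemma 2.1(b), $P$ has closed range on $\{\operatorname{tr}_+u=0\}$. By Lemma 2.1(c), its cokernel is trivial. Properties (G2) and (G3) follow from (2.1). ∎

### 2.3 The leading symbol

The norms $\|\nabla v\|_{L^2}$, $\|v\|_{L^6}$ and $\|Pu\|_{L^2}$ scale in the same way. Consequently, at scale $\varepsilon$ and for data supported in $B_\rho^+$,
$$\|GF\|_{\mathbf H(B_\rho^+)}+\|u^f\|_{\mathbf H(B^+_\rho)}\le C_\rho(\|F\|+\|f\|_{H^{1/2}}). \tag{2.5}$$
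The same holds for the adjoint problem.

For fixed $f$, every weak limit of $u^f$ as $\varepsilon\to0$ is a model solution with $v\in\dot H^1$ and incoming data $f$. This limit is unique by Lemma 2.1(a). Thus $u^f$ converges, smoothly in the interior. The rescaled reflection operators converge weakly to an $L^2$-isometric operator $R^0_\nu$ that depends only on $\nu$.

**Lemma 2.4.** *Under (1.3), $\nu_1=\nu_2$ on $\Gamma$, and the normalized reflection operators are equal. Hence $\operatorname{tr}u_1^f=\operatorname{tr}u_2^f$ and $\operatorname{tr}u_1^{\dagger f}=\operatorname{tr}u_2^{\dagger f}$ on $\Gamma$, for all $f$ supported in $\Gamma$.*

*Proof.* After normalization, (1.3) reads $R_2=e^{ic}\chi R_1\chi$ with $\chi=\Omega_2^{-i\nu_2}\Omega_1^{i\nu_1}$. Rescaling multiplies traces by $\varepsilon^{i\nu\alpha^3}$. Therefore
$$R^0_{\nu_2}=\lim_{\varepsilon\to0} e^{ic}\chi(p)^2\varepsilon^{2i(\nu_1-\nu_2)}R^0_{\nu_1}.$$
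Existence of this limit forces $\nu_1=\nu_2$, and then $e^{ic}\chi(p)^2=1$ for all $p$. So $\chi$ is constant and $R_2=R_1$. The statement on adjoints follows from (2.2). ∎

## 3. The transfer functional

From now on (1.3) holds, and we identify the two boundary charts. We write $B(y,\rho)$ for closed balls of the hyperbolic metric $|dx|^2/x_3^2$. Sections 3 to 5 use only (G1) and (G2).

### 3.1 Construction

The following is a Runge approximation lemma. Its quantitative part follows the duality method of [RS].

**Lemma 3.1.** *(a) Let $E\subset\Sigma^\circ$ be compact with connected complement. Every solution near $E$ is a uniform limit on $E$ of solutions $u^f$, with $f$ supported in any prescribed disc of $\Gamma$.*

*(b) At scale $\varepsilon$, let $u\in\mathcal N(B_2^+)$ have $L^2$ norm one, and let $\tau\ge0$. There is $f$ supported in $1.1\le|x'|\le2$ with*
$$\|f\|_{H^1}\le Ce^{C\tau},\qquad\|u-u^f\|_{L^2(B_1^+)}\le Ce^{-\tau}.$$
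*The same holds for two concentric hyperbolic balls about $(0,0,1)$, with $f$ supported in $D_1$.*

*Proof.* Let $F$ be supported in the smaller set, and put $z=G^\dagger F$. Let $\chi$ equal one near that set and be supported where $u$ is defined. Then $\langle u,F\rangle=\langle[P,\chi]u,z\rangle$.

For (a), let $F$ be a measure annihilating all the $u^f$. By (2.2), $\operatorname{tr}z=0$ on the disc. Hence $z=0$ off $E$, and $\langle u,F\rangle=0$.

For (b), let $D'$ be the allowed support of $f$. In the half-ball case, choose $\chi$ so that $\operatorname{supp}d\chi$ meets the boundary inside $D'$. Lemma 2.2, the three-ball inequality and (2.5) give, for some $\vartheta>0$,
$$|\langle u,F\rangle|\lesssim\|\operatorname{tr}z\|_{H^{-1}(D')}^\vartheta\|F\|^{1-\vartheta}\lesssim e^{C\tau}\|\operatorname{tr}z\|_{H^{-1}(D')}+e^{-\tau}\|F\|.$$
The Hahn-Banach theorem and (2.2) now produce $f$. ∎

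**Lemma 3.2.** *There is $\rho>0$ such that each $u\in\mathcal N_1(B_2^+)$ has a unique companion $u'\in\mathcal N_2(B^+_\rho)$ with the same trace on $D_\rho$, and $\|u'\|\lesssim\|u\|$. The same holds with the indices exchanged, and for the adjoint boundary condition.*

*Proof.* Normalize $\|u\|=1$. Let $f_k$ be given by Lemma 3.1(b) with $\tau=k$, and put $d_k=f_{k+1}-f_k$. By Lemmas 2.1(b) and 2.4, the trace of $u_2^{d_k}$ on $D_{1/2}$ is $O(e^{-k})$. By (2.5), its norm on $B_1^+$ is $O(e^{Ck})$. Lemma 2.2, with $\vartheta$ close to $1$, makes it $O(e^{-k/2})$ on a smaller half-ball. So $u_2^{f_k}$ converges there. Uniqueness also follows from Lemma 2.2. ∎

**Proposition 3.3.** *There are $\rho_0,C$ such that, for $y$ close to a given point of $\Gamma$ and all $f\in C_c^\infty(\Gamma)$,*
$$|u_2^f(y)|\le C\sup_{B(y,\rho_0)}|u_1^f| .$$

*Proof.* Rescale so that $y=(0,0,1)$. Fix a unit spinor $e$ and put $l(f)=\langle u_2^f(y),e\rangle$. Choose $\rho_1$ so large that elements of $\mathcal N_1(B^+_{\rho_1})$ have companions on $B_2^+$.

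On the half-shell $\mathcal O_1=\{\rho_1<|x|<\rho_1+3,\ x_3\geq0\}$, define $K\in L^2$ by $\langle F,K\rangle=\langle(G_1F)'(y),e\rangle$. If $f$ vanishes on $D_{\rho_1}$, the companion of $u_1^f$ is $u_2^f$. So (2.3) gives
$$\langle P_1v,K\rangle=-l(\operatorname{tr}_+v) \tag{3.1}$$
for $v\in\mathbf H$ compactly supported in $\mathcal O_1$.

Next let $z=G_2^\dagger(e\delta_y)$, so that $l(f)=-i\langle f,\operatorname{tr}_+z\rangle$. Near the boundary, $z$ solves the homogeneous adjoint problem. Its companions on small half-balls glue to a $P_1$-solution $z'$ on a strip $\mathcal O_2=\{|x'|<\rho_1+3,\ 0\le x_3<c\}$. By (2.1), $z'$ satisfies (3.1) on $\mathcal O_2$.

By Lemma 2.1(c), $K-z'$ is a solution with zero trace on the overlap, so it vanishes there. Thus $K$ extends to $\mathcal O_1\cup\mathcal O_2$, with uniformly bounded norm, and satisfies (3.1) on this union.

Let $u=u_1^f$. Take $\chi$ equal to one on $B^+_{\rho_1+1}$ and supported in $B^+_{\rho_1+2}$. Let $\chi_0$ be $\chi$ times a function of $x_3$ that vanishes below $c/4$ and equals one above $c/2$. By (2.3), $G_1[P_1,\chi]u=u_1^{(1-\chi)f}$ on $B^+_{\rho_1}$. Hence $\langle[P_1,\chi]u,K\rangle=l((1-\chi)f)$. Applying (3.1) to $v=(\chi-\chi_0)u$ yields
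$$l(f)=\langle[P_1,\chi_0]u,K\rangle .$$
The support of $\chi_0$ is a fixed compact subset of the open half-space, which proves the claim. ∎

We say that a compact set $E$ *carries* $T_y$ if $|u_2^f(y)|\le C\sup_E|u_1^f|$ for all $f$. If $E$ has connected complement, Lemma 3.1(a) extends $T_y$ uniquely to all $P_1$-solutions near $E$. Where the bound is locally uniform in $y$, the function $Tu:y\mapsto T_yu$ solves $P_2Tu=0$.

We write $\mathrm{ev}_y$ for evaluation at $y$. We write $\|\cdot\|_\delta$ for the norm of a functional on solutions near $B(y,\delta)$, relative to the supremum on that ball.

### 3.2 Reducing the carrier

Call $\phi$ a *weight* for a metric if $d\phi\ne0$ and $\operatorname{Hess}\phi$ has positive trace on every 2-plane containing $\nabla\phi$. This notion is conformally invariant. By [H, Theorem 8.3.1], if $L$ has the corresponding scalar Laplace principal part, then
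$$\|e^{\tau\phi}v\|\lesssim\|e^{\tau\phi}Lv\|$$
for large $\tau$ and $v$ supported in a fixed compact set. Matrix lower order terms are absorbed in the usual way. We apply this to $P_j^2$.

**Lemma 3.4.** *Let $B'\Subset B$ be balls in $\Sigma_1^\circ$ and let $U\Subset\Sigma_2^\circ$ be open. Assume that $B'$ carries $T_y$ uniformly for $y$ near $\bar U$.*

*(a) Let $\phi$ be a weight on $\bar B$ and $-\psi$ a weight on $\bar U$. Assume that $B'\cap\{\phi\le\psi(y)\}$ carries $T_y$ uniformly for $y\in U$ near $\partial U$. Then, for every $\delta>0$, the set $\bar B\cap\{\phi\le\psi(y)+\delta\}$ carries $T_y$, locally uniformly in $y\in U$.*

*(b) Suppose finitely many subsets of $\bar B$ carry $T_y$ and are star-shaped about one point in some chart. Then every compact neighborhood of their intersection carries $T_y$.*

*The constants are uniform for the rescaled families above.*

*Proof.* (a) Fix $y$ and put $c=\psi(y)+\delta/2$. Let $u=u_1^f$ be bounded by one on $\bar B\cap\{\phi\le\psi(y)+\delta\}$. Let $\chi=1$ on $\{\phi\le c\}$ and $\chi=0$ on $\{\phi\ge c+\delta/4\}$.

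By duality, the Carleman estimate solves $P_1^2z_\tau=[P_1,\chi]u$ on $B$ with $\|e^{-\tau(\phi-c)}z_\tau\|\lesssim1$. Then $u_\tau=\chi u-P_1z_\tau$ is a solution on $B$. Interior estimates give
$$d_\tau:=u_{\tau+1}-u_\tau=O(\tau^Ce^{\tau(\phi-c)})\quad\text{on }B'.$$
Hence $Td_\tau=O(\tau^Ce^{\tau(\psi-c)})$ near $\partial U$. The Carleman estimate with weight $-\psi$, applied to a cutoff of $Td_\tau$, extends this bound to $U$. So $\sum_\tau T_yd_\tau$ converges, with a uniform bound.

The same argument applies to $u-u_\tau$, with a constant depending on $u$. It shows that $T_yu_\tau\to T_yu$, and (a) follows.

(b) Work with one component of $T_y$. Off the $i$-th carrier $E_i$, define $K_i$ by $\langle F,K_i\rangle=T_y(G_1F)$. Then $P_1K_i=0$. The $K_i$ agree outside $\bar B$, and the complement of $E_i\cup E_j$ is connected. So they define a single solution $K$ off $\bigcap E_i$.

If $\chi=1$ near $\bar B$, then $\chi u=G_1[P_1,\chi]u$, so $T_yu=\langle[P_1,\chi]u,K\rangle$. Since $P_1K=0$, we may replace $\chi$ by any cutoff equal to one near $\bigcap E_i$. ∎

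**Proposition 3.5.** *For every $\delta>0$, the ball $B(y,\delta)$ carries $T_y$ when $y_3$ is small, and $\|T_y-\mathrm{ev}_y\|_\delta\to0$ as $y_3\to0$.*

*Proof.* Rescale so that $y=(0,0,1)$. Map the half-space to the unit ball by a Möbius transformation sending $y$ to $0$. On compact sets, both metrics converge to a conformally Euclidean one.

Fix a small $\eta$. By Proposition 3.3, for $1-2\eta\le|z|\le1-\eta$ the functional $T_z$ is carried within Euclidean distance $C\eta$ of $z$. Apply Lemma 3.4(a) with $U=\{|z|<1-\eta\}$ and
$$\phi=e\cdot x+\eta|x|^2,\qquad\psi=e\cdot z-\eta|z|^2+C'\eta ,$$
where $e$ runs through the six coordinate directions. By Lemma 3.4(b), $T_y$ is carried by a ball of radius $O(\eta)$. Thus $B(y,\delta/2)$ carries $T_y$ with a uniform constant when $y_3$ is small.

Now let $|u|\le1$ on $B(y,\delta)$. Lemma 3.1(b) gives $f$ with $\|f\|_{H^1}\lesssim e^{C\tau}$ and
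$$|T_yu-u(y)|\lesssim e^{-\tau}+|u_2^f(y)-u_1^f(y)|.$$
For fixed $\tau$, these $f$ lie in a compact subset of $H^{1/2}$. By Section 2.3 and Lemma 2.4, the last term tends to zero uniformly in $f$. ∎

## 4. Moments of the transfer functional

Fix $p\in\Gamma$ and work at a small scale $\varepsilon$, on a large bounded part of the half-space. We measure every object at a point $c$ in *hyperbolic units*, that is, after the dilation taking $c$ to $(0,0,1)$. "Bounded" and "$o(1)$" refer to these units, include derivatives of each order, and are uniform in $c$. Here $o(1)$ means as $\varepsilon\to0$. By interpolation, a small bounded quantity has small derivatives, with an arbitrarily small loss in the exponent.

### 4.1 Normalization

Fix an integer $L$. For each $c$ and each $\gamma\in\mathbb N^2$ with $|\gamma|\le L+1$, there is a matrix solution $u_{c,\gamma}$ of $P_1u=0$ near $B(c,2)$ with
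$$u_{c,\gamma}|_{x_3=c_3}=\frac{(x'-c')^\gamma}{\gamma!}I+O(|x'-c'|^{L+2}).$$
It is bounded and depends smoothly and boundedly on $c$.

Indeed, $P_0u=0$ is an ordinary differential equation on polynomials in $x'$, so such solutions exist for $P_0$. For $P_1=P_0+o(1)$, correct them using a right inverse of $P_0$ on $B(c,3)$ and a Neumann series. Then adjust the jets by inverting a matrix close to the identity. The same construction prescribes finite Cauchy jets of solutions of $(x_3P_1)^2v=0$.

Put $t_\gamma=T_yu_{c,\gamma}$ and $b_\gamma=t_0^{-1}t_\gamma$. We determine $y=\Psi(c)$ by the three real equations
$$\operatorname{Re}\operatorname{Tr}b_{(1,0)}=\operatorname{Re}\operatorname{Tr}b_{(0,1)}=\operatorname{Re}\operatorname{Tr}\big(a_0^1b_{(1,0)}+a_0^2b_{(0,1)}\big)=0 . \tag{4.1}$$
By Proposition 3.5, the first moments equal $(y-c)_j+(y-c)_3a_0^j+O(|y-c|^2)+o(1)$. So the implicit function theorem applies and gives $\Psi=\mathrm{id}+o(1)$. In particular, $\Psi$ is a diffeomorphism onto its image. Put $U=t_0=I+o(1)$.

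We replace $u_2^f$ by $U^{-1}u_2^f\circ\Psi$, and transport $T$ and $P_2$ accordingly. We also multiply $P_2$ by a positive function so that its metric satisfies $h_2^{33}=1$. The second equation becomes $(\partial_3-D_2)u=0$, and
$$M:=D_2-D_1=o(1),\qquad b_\gamma(x)=T_xu_{x,\gamma},\qquad b_0=I,\qquad b_\gamma=o(1)\ \ (\gamma\neq0).$$
Proposition 3.5 still holds.

Write $h_2^{-1}=h_1^{-1}+\mathfrak m$. The real tensor $\mathfrak m$ is bounded by the principal symbol $M_1(\xi)$ of $M$. The Clifford relation for $P_2$ reads
$$(a+M_1)^2+2\mathfrak m^{3j}\xi_j(a+M_1)+|\xi|_x^2+\mathfrak m^{jk}\xi_j\xi_k=0. \tag{4.2}$$

### 4.2 The moment estimate

Let $\mathcal C(c)=\{x:0<x_3\le c_3-|x'-c'|\}$ be the cone below $c$. If $x\in\mathcal C(c)$, then $\mathcal C(x)\subset\mathcal C(c)$.

**Lemma 4.1.** *Let $b(x,\xi)$ be a bounded matrix-valued polynomial in $\xi\in\mathbb R^2$, homogeneous of degree $\ell\ge1$. Let $\mathcal D_0=a_0(\xi)\partial_3+\xi\cdot\partial'$, and let $\mathcal D=\mathcal D_0+o(1)$ be a real-linear first order operator. Then, for some $k$ and small $\varepsilon$,*
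$$\sup_{\mathcal C(c)}|b|\lesssim\sup_{\mathcal C(c)}\sum_{j\le k}|\nabla^j\mathcal Db| .$$
*Here $b$ is regarded as the symbol of an operator of order $\ell$, so its size in hyperbolic units is $x_3^{-\ell}|b|$.*

*Proof.* For $\zeta\in\mathbb C^3\setminus0$, the symbol $\zeta_3a_0(\xi)+\zeta'\cdot\xi$ divides the nonzero polynomial $(\zeta'\cdot\xi)^2+\zeta_3^2|\xi|^2$. It is therefore injective on polynomials in $\xi$. By the Nullstellensatz (compare [Sm]), there is $k$ such that every derivative of $b$ of order $k+1$ is a constant linear combination of derivatives of $\mathcal D_0b$ of order $k$. On a truncated cone, this gives
$$\|b\|_{C^{k+1}}\lesssim\|\mathcal D_0b\|_{C^k}+\|b\|_{C^0},$$
and the perturbation can be absorbed.

Suppose the lemma fails along a sequence. Normalize the supremum to one, and rescale at a point where $|b|\ge1/2$. A subsequence converges on $\mathcal C(0,0,1)$ to a nonzero solution of $\mathcal D_0b=0$ with $|b|\lesssim x_3^\ell$. Its derivatives of order $k+1$ vanish, so it is a polynomial in $x$, and it vanishes on $x_3=0$. Since $a_0(\xi)$ is invertible for real $\xi\neq0$, its lowest coefficient in $x_3$ vanishes. This is a contradiction. ∎

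**Proposition 4.2.** *Let $J\geq1$ and $L=3J+1$, and let $\varepsilon$ be small. Suppose that $s\le1/10$ and $\|T_x\|_{5s}\le C_0$ for all $x\in\mathcal C(c)$. Then $\|T_c-\mathrm{ev}_c\|_1\le Cs^{2J+1}$, with $C$ independent of $s,c,\varepsilon$.*

*Proof.* Let $\mathcal B=\sum_{1\le|\gamma|\le L}b_\gamma\partial'^\gamma$, and let $b_\ell(x,\xi)=\sum_{|\gamma|=\ell}b_\gamma\xi^\gamma$. For a solution $u$, the difference $u-\sum_{|\gamma|\le L}u_{x,\gamma}\,\partial'^\gamma u(x)$ has zero tangential $L$-jet at $x$. By the equation, its full $L$-jet vanishes. Therefore
$$Tu=u+\mathcal Bu+O(s^{L+1})\quad\text{on }\mathcal C(c). \tag{4.3}$$

Let $\mathfrak b=o(1)$ be the supremum on $\mathcal C(c)$ of the coefficients of $\mathcal B$ and $M$. Write $f\approx0$ if $\sup_{\mathcal C(c)}|f|\lesssim(s^{L+1}+\mathfrak b^2)^\vartheta$ for every $\vartheta<1$. For bounded $f$, this property passes to derivatives by interpolation inside the cone.

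Apply $\partial_3-D_2$ to (4.3) and test on the $u_{x,\gamma}$. The product $M\mathcal B$ is quadratic, so it is $\approx0$. We obtain
$$\partial_3\mathcal B+[\mathcal B,D_1]-M\approx0, \tag{4.4}$$
where $\partial_3$ acts on the coefficients.

We show that $b_\ell\approx0$ by descending induction on $\ell\ge1$. Assume this for all higher degrees. The terms of degrees $\ell+1$ and $\ell$ in (4.4) give $[b_\ell,a]\approx0$ and
$$\partial_3b_\ell-a^j\partial_jb_\ell+i\nu x_3^{-1}[b_\ell,\alpha^3]+o(1)b_\ell+Z_\ell\approx0 .$$
Here $Z_\ell=[b_{\ell-1},a]$ for $\ell\geq2$, and $Z_1=-M_1$.

Take the anticommutator with $a$. The term $[b_{\ell-1},a]$ disappears exactly, because $a^2$ is scalar. The singular term becomes $\approx0$, because $a$ anticommutes with $\alpha^3$ and $[b_\ell,a]\approx0$. For $\ell\geq2$ we are left with $(\mathcal D_0+o(1))b_\ell\approx0$. Lemma 4.1 then gives $b_\ell\approx0$.

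For $\ell=1$, relation (4.2) gives instead
$$(2\mathcal D_0+o(1))b_1\approx-\mathfrak m^{jk}\xi_j\xi_k-2\mathfrak m^{3j}\xi_j\,a . \tag{4.5}$$
A linear symbol that commutes with $a_0(\xi)$ has the form $v_1\xi_1+v_2\xi_2+v_3a_0(\xi)$, with $v_1,v_2,v_3$ commuting with $a_0^1$ and $a_0^2$. To see this, expand in the basis $1,a_0^1,a_0^2,a_0^1a_0^2$ over their commutant. For such a symbol, (4.1) says that $\operatorname{Re}\operatorname{Tr}v_j=0$. Its image under $\mathcal D_0$ is
$$\xi_j\xi_k\partial_jv_k-|\xi|^2\partial_3v_3+a_0(\xi)\,\xi_j(\partial_3v_j+\partial_jv_3).$$
The traces of this expression, and of its product with $a_0(\xi)$, have zero real part.

Our $b_1$ has this form up to $o(1)b_1$ and terms $\approx0$. Since $\mathfrak m$ is real, taking these two real traces in (4.5) gives $\mathfrak m\approx o(1)b_1+o(1)\nabla b_1$. Thus $(\mathcal D_0+o(1))b_1\approx0$, and again $b_1\approx0$.

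Now (4.4) gives $M\approx0$. Hence $\mathfrak b\lesssim(s^{L+1}+\mathfrak b^2)^{3/4}$. Since $\mathfrak b$ is small, $\mathfrak b\lesssim s^{3(L+1)/4}\le s^{2J+1}$. The result follows from (4.3). ∎

## 5. Shrinking spheres and local uniqueness

We choose, in this order, an integer $\ell_0$ (in Lemma 5.3), then $J=\ell_0+4$ and $L=3J+1$, then a small $\eta$, and finally a small $\varepsilon$.

### 5.1 The radius function

Put $t(x)=x_3+|x'|^2/1000$. On $\{t\le4\}$ define, for $0<\mu\le1$,
$$H_\mu(t)=\tfrac12\Big(t-1+\sqrt{(t-1)^2+\mu^2}\Big),\qquad s=s_\mu(x)=\eta\exp\Big(-4\int_{t(x)}^4\frac{dt'}{H_\mu(t')}\Big).$$
The function $s$ increases with $t$ and with $\mu$, so $s\le s(c)$ on $\mathcal C(c)$. It is comparable to $\eta$ if $\mu=1$ or $t\ge2$. For each $\mu$ it has a positive lower bound, and $\log s_\mu$ is continuous in $\mu$, uniformly in $x$. On $\{t<1\}$, it tends to zero with $\mu$.

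Put $\varkappa=s^{3/4}$ and $\hat g_j=(sx_3)^{-2}h_j$. A unit $\hat g_j$-ball is nearly a hyperbolic ball of radius $s$.

**Lemma 5.1.** *The sectional curvatures of $\hat g_1$ are at most $-s^2/4$. In this metric, $|\nabla^k\log s|\lesssim\varkappa^k$ for $k\geq1$ and $|\nabla^k\mathrm{Rm}|\lesssim\varkappa^{k+2}$ for $k\ge0$, uniformly in $\mu$ and $\eta$.*

*Proof.* We have $H/4\le H'\le1$ and $|H^{(k)}|\lesssim H^{1-k}$. Integrating $(\log H)'\le1/H$ gives $H\ge s^{1/4}$. These facts yield the derivative bounds.

Write $\hat g_1=e^{2\omega}h_1$ with $\omega=-\log x_3+F(t)$. Then $F'=-4/H$ and $F''\ge|F'|/4$. A plane $\Pi$ with unit normal $n$ has curvature $e^{-2\omega}(K_{h_1}-Q)$, where $K_{h_1}=o(1)$ and
$$Q=\operatorname{Tr}_\Pi\operatorname{Hess}\omega+(\partial_n\omega)^2\ge\frac{1-n_3^2-o(1)}{x_3^2}+\Big(\frac{n_3}{x_3}+|F'|\partial_nt\Big)^2+F''\big|dt|_\Pi\big|^2-\frac{|F'|}{200}.$$
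Note that $|dt-dx_3|\le0.13$ and $x_3\le4$. If $n_3^2\ge1/2$, the cross term in the square exceeds $|F'|/6$. If $n_3^2\le1/2$, the third term exceeds $|F'|/13$. In both cases $Q\ge(1/2-o(1))x_3^{-2}$. ∎

Our bootstrap hypothesis is
$$\|T_x-\mathrm{ev}_x\|_1\le s_\mu(x)^{2J}\quad\text{on }\{t\le4\}. \tag{H$_\mu$}$$
For a $P_1$-solution $u$ we have $Mu=(\partial_3-D_2)(Tu-u)$. Interpolation on cones therefore gives, under (H$_\mu$),
$$M,\ \mathfrak m=O(s^J)\quad\text{with all derivatives}. \tag{5.1}$$
For small $\eta$, Lemma 5.1 then holds for $\hat g:=\hat g_2$ as well, with curvature at most $-s^2/5$.

### 5.2 Continuation of the carrier

**Lemma 5.2.** *Assume* (H$_\mu$). *Every $x$ with $t(x)\le3.5$ has a neighborhood on which $T$ is uniformly carried by a compact subset of the open unit $\hat g$-ball about $x$.*

*Proof.* The hypothesis holds for all parameters in $[\mu,1]$, and we decrease the parameter from $1$. By Proposition 3.5, the conclusion holds at $1$. It also holds at every parameter where $t\ge2$, and in a layer near $x_3=0$. The remaining region is compact, so the set of good parameters is open.

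At a limit of good parameters, $T$ is carried, locally uniformly, by the balls of any radius greater than one. We must improve this near a point $x_0$ with $t(x_0)<2$.

Fix $z_0$ on the unit sphere about $x_0$. Take $\hat g_1$-normal coordinates $z$ centered at $z_0$, and let $e\cdot dz$ be the outward unit conormal of the sphere there. Put
$$\phi=e\cdot z+\varkappa(x_0)\,(|z|^2+\delta^2)^{3/2}.$$
The Hessian of $e\cdot z$ is $O(\varkappa^2|z|)$. So $\phi$ is strictly $\hat g_1$-convex, and is a weight, on the $\hat g_1$-ball $B$ of radius $3$ about $x_0$. By (5.1), its $\hat g$-Hessian at $z_0$ is $O(\delta+s^J)$.

Let $\psi_0(x)$ be the maximum of $\phi$ on the unit ball about $x$. The ball is nearly round and $\phi$ is nearly linear. So the maximum is attained at one nondegenerate point $z(x)$, and $z(x_0)=z_0$.

Let $d$ be the $\hat g$-distance. Differentiate $d(x,z(x))=1$ twice along a geodesic through $x_0$ with velocity $X$. With $Z=dz(X)$, we obtain
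$$\operatorname{Hess}\psi_0(X,X)=\operatorname{Hess}\phi(Z,Z)-|d\phi|\operatorname{Hess}d\big((X,Z),(X,Z)\big)\le-cs^2|X^\perp|^2+O(\delta+s^J)|X|^2 .$$
The inequality is the second variation formula with Lemma 5.1. Here $X^\perp$ is the part of $X$ orthogonal to the geodesic from $x_0$ to $z_0$, whose direction is that of $\nabla\psi_0$. Thus $-\psi_0$ is a weight near $x_0$ if $\delta$ is small.

Take $\psi=\psi_0+\delta'(d(x,x_0)^2-\rho^2/2)$ on the ball of radius $\rho$ about $x_0$, with $\rho,\delta'$ small. Lemma 3.4(a) shows that $T$ is carried near $x_0$ by $\bar B\cap\{\phi\le\phi(z_0)-c'\}$, for some $c'>0$. This set is convex, contains $x_0$ and omits $z_0$.

Finitely many such sets have an intersection that misses the whole unit sphere. Lemma 3.4(b) finishes the proof. ∎

### 5.3 The uniform bound

**Lemma 5.3.** *Under* (H$_\mu$), *we have $\|T_x\|_{5s(x)}\le C_0$ on $\{t\le4\}$, with $C_0$ independent of $\mu$ and of small $\eta$.*

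*Proof.* For $t\ge2$ this follows from Proposition 3.5. In the rest of the proof, derivatives and integrals refer to $\hat g$.

*Step 1: a density on the sphere bundle.* Put $L_j=s^{5/2}(x_3P_j)^2s^{-1/2}$. By conformal covariance of the Laplacian, $L_j$ is $-\Delta_{\hat g_j}$ plus first order terms of size $O(s)$ and a potential of size $O(\varkappa^2)=O(s)$.

If $L_1v=0$, then $u=x_3P_1s^{-1/2}v$ solves $P_1u=0$. Set $Sv=s^{1/2}(Tu-u)$. By (5.1),
$$|L_2Sv|\lesssim s^{J-1}\sum_{j\le3}|\nabla^jv| . \tag{5.2}$$
Let $f(x)$ be the restriction of $v\circ\exp_x$ to the unit sphere of the tangent space at $x$. It determines $v$ in the ball. By Lemma 5.2,
$$Sv(x)=\int_{\mathbb S^2}k(x)f(x),$$
where $k$ is a smooth matrix-valued function on the sphere bundle over $\{t\le3.5\}$.

*Step 2: the equation for $k$.* Let $\nabla_j$ be the horizontal derivatives on the sphere bundle and $\Delta=\nabla_j\nabla_j$. Write $\varkappa^n\mathcal P^i$ for families of scalar pseudodifferential operators of order $i$ on the sphere whose seminorms are $O(\varkappa^n)$ and gain a factor $\varkappa$ with each horizontal derivative. Write $s\mathcal P^i$ for matrix families with seminorms and derivatives $O(s)$.

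In normal coordinates, the metric and the Jacobi fields differ from the Euclidean ones by $O(\varkappa^2)$, with the same gain for derivatives. The Dirichlet-to-Neumann operator of the ball is a pseudodifferential operator of order one that depends smoothly on the coefficients. Lower order coefficients change it only at order zero. Hence $\nabla_jf=B_jf$, with
$$B_j\in B_j^0+\varkappa^2\mathcal P^1+s\mathcal P^0 .$$
Here $B_j^0f$ is the boundary value of the $j$-th derivative of the Euclidean harmonic extension of $f$. Since $\sum(B^0_j)^2=0$, we also have $\Delta f\in(\varkappa^2\mathcal P^2+s\mathcal P^1)f$.

Insert these relations in (5.2). The boundary values of solutions on larger balls are dense, by Runge approximation. So we obtain
$$\mathcal Qk=O(s^{J-1})\ \text{ in }L^2(\mathbb S^2),\qquad \mathcal Q=\Delta+2X+E+E', \tag{5.3}$$
where
$$X=(B_j^0)^*\nabla_j,\qquad E\in\varkappa^2\mathcal P^1\nabla+\varkappa^2\mathcal P^2,\qquad E'\in s\mathcal P^0\nabla+s\mathcal P^1 .$$

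*Step 3: a coercive estimate.* Let $\Lambda=\ell+1$ on spherical harmonics of degree $\ell$. We claim that for compactly supported smooth $k$,
$$\|\Lambda^{1/2}\nabla k\|^2+\|s\Lambda^{3/2}k\|^2\lesssim\|\mathcal Qk\|^2+\|s\Lambda k\|^2 . \tag{5.4}$$

The operator $X$ raises the degree by one, so we may compute $\|Xk\|^2-\|X^*k\|^2$ one degree at a time (compare [PSU]). Identify a harmonic of degree $\ell$ with a harmonic polynomial in $Z\in\mathbb R^3$. Use the Fock norm, for which $Z_j$ is the adjoint of $\partial_{Z_j}$. Its square is $(2\ell+1)!!$ times the mean square on the sphere.

Put $\operatorname{div}=\partial_{Z_j}\nabla_j$. Then
$$Xk=(2\ell+3)\Big(Z_j\nabla_jk-\frac{|Z|^2\operatorname{div}k}{2\ell+1}\Big),\qquad X^*k=-\operatorname{div}k .$$
In Fock norms, integration by parts gives
$$\|Z_j\nabla_jk\|^2=\|\nabla k\|^2+\|\operatorname{div}k\|^2+\mathcal R,\qquad \mathcal R=-\int\sum_{i<j}K_{ij}\,|(Z_i\partial_{Z_j}-Z_j\partial_{Z_i})k|^2 .$$
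Here $K_{ij}$ are the sectional curvatures in a frame that diagonalizes the curvature operator. Thus $\mathcal R\ge\frac15\ell(\ell+1)\|sk\|^2$.

Passing to the harmonic part subtracts $\frac2{2\ell+1}\|\operatorname{div}k\|^2$. It follows that $(2\ell+1)!!$ times the sphere quantity $\|Xk\|^2-\|X^*k\|^2$ equals, in Fock norms,
$$(2\ell+3)\big(\|\nabla k\|^2+\mathcal R\big)-\frac4{2\ell+1}\|\operatorname{div}k\|^2 .$$
We have $|\operatorname{div}k|^2\le(\ell+2)|\nabla k|^2$, and $\operatorname{div}k=0$ when $\ell=0$. So $\langle[X^*,X]k,k\rangle+\|sk\|^2$ dominates the left side of (5.4).

Now let $\mathcal Q_0=\Delta+2X+E$, and use $\|\mathcal Q_0k\|^2\ge\langle[\mathcal Q_0^*,\mathcal Q_0]k,k\rangle$. We estimate this commutator by three rules:

- commuting two scalar operators on the sphere lowers the order by one;
- the $B_j^0$ are parallel;
- $[\nabla_i,\nabla_j]\in\varkappa^2\mathcal P^1$.

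Applying them to each pair of terms gives
$$[\mathcal Q_0^*,\mathcal Q_0]-4[X^*,X]\in\varkappa^2\mathcal P^1\nabla^2+\varkappa^2\mathcal P^2\nabla+\varkappa^3\mathcal P^3 .$$
Since $\varkappa^2=s\cdot s^{1/2}$ and $\varkappa^3=s^2\cdot s^{1/4}$, one integration by parts bounds the form of this remainder by $C\eta^{1/4}$ times the left side of (5.4). Finally, $\|E'k\|\lesssim\|s\nabla k\|+\|s\Lambda k\|$. This proves (5.4).

*Step 4: localization.* Fix $x_0$ with $t(x_0)\le2$. Let $\chi=\chi_1(t)e^{-3d}$, where $d$ is a smoothing of the hyperbolic distance to $x_0$. The cutoff $\chi_1$ equals one for $t\le3$ and zero for $t\ge3.5$. The hyperbolic integral of $\chi^2$ is bounded.

For fixed $\mu$, the density $k$ and its derivatives are bounded near $x_3=0$ by Proposition 3.5. So (5.4) applies to $\chi k$.

Where $\chi_1=1$, we have $|[\mathcal Q,\chi]k|\lesssim s\chi(|\nabla k|+|\Lambda k|)$. On $3\le t\le3.5$, the density and its derivatives tend to zero with $\varepsilon$, for fixed $\eta$ and uniformly in $\mu$. The term $\|s\Lambda\chi k\|$ is absorbed on degrees above some $\ell_0$. This $\ell_0$ is independent of $J,\eta,\mu$, once $\eta$ and $\varepsilon$ are small. The $\hat g$-volume is comparable to $s^{-3}$ times the hyperbolic volume, so (5.3) gives
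$$\|s\chi k\|^2\lesssim1+\|s\chi k_{\le\ell_0}\|^2 . \tag{5.5}$$

To estimate the low degrees, let $Y$ be a harmonic of degree $\ell\le\ell_0$. Section 4.1 provides a bounded solution $v_0$ of $(x_3P_1)^2v_0=0$ near $B(x,2)$. We choose it to vanish to order $\ell$ at $x$, with leading term the harmonic polynomial of $Y$ up to $o(1)$.

Then $v=s(x)^{-\ell-1/2}s^{1/2}v_0$ has boundary values $Y+O(\varkappa)+o(1)$. By (H$_\mu$), $Sv(x)=O(s^{2J-\ell})$. Therefore
$$|k_{\le\ell_0}|\lesssim s^{2J-\ell_0}+(\varkappa+o(1))|k| ,$$
and (5.5) gives $\|s\chi k\|\lesssim1$.

Thus, if $|v|\le1$ on the $\hat g$-ball of radius $3$ about $x_0$, the $L^2$ norm of $Sv$ on the unit ball is $O(1/s)$. By (5.2) and interior estimates, $|Sv(x_0)|\lesssim1/s$.

Finally, let $u$ be a $P_1$-solution bounded by one on $B(x_0,5s)$. Local solvability at scale $s$ gives $u=x_3P_1s^{-1/2}v$ on the ball of radius $3$, with $|v|\lesssim s^{3/2}$. Hence $|T_{x_0}u-u(x_0)|\lesssim1$. ∎

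### 5.4 The local theorem

We return to the original operators (1.2). An *equivalence* is a pair $(\Psi,U)$ with $P_2U=UP_1$, where $\Psi$ is an orientation-preserving local isometry and $U$ is its spin lift multiplied by a phase function. An equivalence preserves $w$, $\Theta$ and $d\mathcal A$.

**Theorem 5.4.** *Assume (1.3). Near each $p\in\Gamma$ there is an equivalence, smooth up to the boundary and equal to the identity on $\Gamma$, such that $u_2^f\circ\Psi=Uu_1^f$ for all $f\in C_c^\infty(\Gamma)$.*

*Proof.* By Proposition 3.5, (H$_1$) holds for small $\varepsilon$. If (H$_\mu$) holds, Lemma 5.3 and Proposition 4.2 improve its right side to $Cs^{2J+1}\le\frac12s^{2J}$. So the set of $\mu\in(0,1]$ for which it holds is open. It is also closed, and hence is all of $(0,1]$. Letting $\mu\to0$ gives $T=\mathrm{ev}$ and $M=0$ on $\{t<1\}$.

Undo the normalizations. The map $\Psi$ is conformal, say $\Psi^*h_2=\rho^2h_1$. Identify the spinor bundles by its spin lift, and absorb the conformal weight in $U$. The new $U$ tends to $I$ at $\Gamma$, by Proposition 3.5 and the construction in Section 4.1.

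Multiply (1.2) by $\gamma_5$. Conformal covariance gives, for some invertible $U'$,
$$\big[\sigma\cdot(-i\nabla+C_2)+\rho Q_2\big]U=U'\big[\sigma\cdot(-i\nabla+C_1)+Q_1\big],$$
where
$$C_j=-\mathcal A_j+\Theta_j\gamma_5,\qquad Q_j=\begin{pmatrix}-w_j&m\\-m&w_j\end{pmatrix}$$
act on the second tensor factor.

The principal symbols show that $U$ commutes with all products $\sigma(\xi)\sigma(\xi')$. So $U'=U$ acts on the second factor only. Comparing the remaining terms yields
$$i\,dU=C_2U-UC_1,\qquad\rho Q_2U=UQ_1 .$$
The $C_j$ are bounded, real and diagonal. Integrating the first equation from $\Gamma$ shows that $U$ is diagonal and unitary. The second equation then gives $\rho mU_{22}=mU_{11}$. Since $m>0$, we get $\rho=1$ and $U_{11}=U_{22}$. It follows that $w_2=w_1$ and $\Theta_2=\Theta_1$, and that $\mathcal A_2$ and $\mathcal A_1$ differ by a gauge transformation.

The isometry $\Psi$ extends continuously by the identity to $\Gamma$. It therefore preserves the distance to the boundary near $p$, and it is the identity in the normal coordinates of $h_1$ and $h_2$. The differential equation for $U$ makes $U$ smooth up to $\Gamma$. Finally, $\Omega_1=\Omega_2$ on $\Gamma$ near $p$. As $p$ is arbitrary, the two normalizations of $f$ coincide. ∎

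## 6. Proof of the main Theorem

We prove Theorem 1.3, which contains Theorem 1.1 by Proposition 2.3. To continue the equivalence into the interior, we remove a ball and treat its boundary as a horizon with $\nu=0$.

### 6.1 Removing a ball

**Lemma 6.1.** *Let $B\Subset\Sigma^\circ$ be a small ball. The operator $P$ on $\Sigma\setminus B$ has a Green operator satisfying* (G1) *and* (G2). *Its solutions with incoming data on $\partial B$ are restrictions of spinors $GF$ with $F\in L^2(B)$.*

*Proof.* Traces on $\partial B$ refer to the normal pointing out of $B$. Let $u=GF$ with $F\in L^2(B)$. By (2.1) on $B$ and (G3), $\|\operatorname{tr}_+u\|\ge\|\operatorname{tr}_-u\|$ on $\partial B$. Hence $\operatorname{tr}_+u=0$ implies $u=0$ outside $B$.

We next show that $F\mapsto\operatorname{tr}_+GF$ has a bounded right inverse on $H^{1/2}(\partial B)$. Take a larger ball $B'$. By Proposition 2.3, there is a solution $u_g$ on the shell $B'\setminus B$ with incoming data $g$ on $\partial B$ and $0$ on $\partial B'$.

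Let $\chi\in C_c^\infty(B')$ equal one near $\bar B$. Extend $\chi u_g$ into $B$ by a linear extension operator, and put $F_g=1_BP(\chi u_g)$. Then
$$GF_g=\chi u_g-z,\qquad z=G[P,\chi]u_g .$$
Since $z$ is smooth near $\bar B$, the map $g\mapsto\operatorname{tr}_+GF_g$ is the identity plus a compact operator.

If $g$ is in its kernel, then $GF_g=0$ outside $B$. So $z$ continues $u_g$ to a solution on all of $B'$ with no incoming data. That solution vanishes, and $g=0$. The map is therefore invertible.

For a source $F$ outside $B$, define the new Green operator as the restriction of $G(F+F')$. Here $F'\in L^2(B)$ is chosen to cancel the incoming trace on $\partial B$. The uniqueness just proved gives (G1) and the last assertion. The same construction applies to $G^\dagger$, and (2.1) on $B$ shows that the two resulting operators are adjoint. ∎

### 6.2 Proof of Theorems 1.1 and 1.3

Let $W\subset\Sigma_1^\circ$ be the open set of points near which there is an equivalence satisfying
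$$u_2^f\circ\Psi=Uu_1^f\quad\text{for all }f\in C_c^\infty(\Gamma). \tag{6.1}$$
By Lemma 3.1(a), the values of the $u_j^f$ at two distinct points can be prescribed independently. So $(\Psi,U)$ is unique at each point, and $\Psi$ is injective on $W$. Identifying points by their evaluations in this way goes back to [LLS].

By Theorem 5.4, a component $W_0$ of $W$ contains a one-sided neighborhood of a disc $\Gamma_0\subset\Gamma$. We show that $W_0=\Sigma_1^\circ$.

*The Green operators agree on $W_0$.* Let $f$ be supported in $\Gamma_0$. The solutions $u_2^{\dagger f}\circ\Psi$ and $Uu_1^{\dagger f}$ have the same trace on $\Gamma_0$, so they agree on $W_0$.

Now let $F_1\in L^2$ vanish outside a ball contained in $W_0$, and define $F_2$ by $F_2\circ\Psi=UF_1$. By (2.2), $G_1F_1$ and $G_2F_2$ have the same trace on $\Gamma_0$. Unique continuation gives
$$(G_2F_2)\circ\Psi=UG_1F_1\quad\text{on }W_0. \tag{6.2}$$

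*Frontier points have interior images.* Suppose $W_0\ne\Sigma_1^\circ$. There is a small geodesic ball $B\subset W_0$ whose boundary meets the frontier of $W_0$ at an interior point $p$. Let $x_k\in B$ tend to $p$. Then $\Psi(x_k)$ is a Cauchy sequence along which $w_2$ is bounded. So it has a limit $p'\in\Sigma_2$.

Suppose that $p'\in\partial\Sigma_2$. By Lemma 2.1(b), $\varrho^{-i\nu\alpha^3}u_2^f$ is continuous up to the boundary. Pass to a subsequence along which the unitary maps $\varrho^{-i\nu\alpha^3}U(x_k)$ converge. Then (6.1) shows that $\operatorname{tr}u_2^f(p')$ is the image of $u_1^f(p)$ under a fixed invertible matrix.

Let $f$ be supported in a disc away from $p'$. The values $u_1^f(p)$ fill $\mathbb C^4$, while $\operatorname{tr}_+u_2^f(p')=0$. This contradiction shows that $p'$ is interior.

*Continuation.* Replace $B$ by a much smaller ball, tangent to it at $p$. Then $\Psi$ is given on $B$ by exponential maps, so it extends to an isometric embedding of $\bar B$. The map $U$ extends smoothly by its differential equation.

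Remove $B$ and $\Psi(B)$, using Lemma 6.1. Choose an isothermal disc about $p$ in $\partial B$ and transport it by $\Psi$. A gauge transformation makes $U$ the identity over this disc. By (6.2) and Lemma 6.1, the two new reflection operators agree there.

Theorem 5.4 gives an equivalence on the outer side of $\partial B$ near $p$, which agrees with $(\Psi,U)$ on $\partial B$. In normal coordinates for $\partial B$, both isometries are the identity. On both sides the phase solves the same first order equation. So the two equivalences glue smoothly.

The solution $u_2^f\circ\Psi-Uu_1^f$ vanishes in $B$, and therefore near $p$. Thus $p\in W$, which contradicts the choice of $p$.

Hence $W=\Sigma_1^\circ$. Exchanging the two spacetimes gives an inverse of $\Psi$, by uniqueness in (6.1). Uniqueness also shows that $\Psi$ agrees with the map of Theorem 5.4 near each point of $\Gamma$. This proves both theorems. ∎

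### 6.3 Proof of Corollary 1.2

If $q=0$ and $\lambda\ne0$, then $w=\lambda/N$ determines $N$, and $d\mathcal A=-\lambda\,d\theta$ determines $d\theta$.

With two energies, the two isometries coincide, since both are the identity on $\Gamma$. The two functions $(\lambda-qV)/N$ determine $N$ and $V$. The two forms $q\,d\mathbf a-\lambda\,d\theta$ determine $d\theta$ and $d\mathbf a$.

In both cases $\Psi^*\theta_2-\theta_1$ is closed, and so equals $d\chi$ for some function $\chi$. The map $(t,x)\mapsto(t-\chi(x),\Psi(x))$ is an isometry of the spacetimes. In the second case it also preserves $dA=-dV\wedge(dt+\theta)-V\,d\theta+d\mathbf a$. ∎
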